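\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\def\C{{\mathbb C}}
\def\H{{\mathbb H}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\newcommand{\cal}{\mathcal}
\def\Sg{{\mathfrak S}}
\def\g{{\mathfrak g}}
\def\GL{\mathrm{GL}}
\def\SU{\mathrm{SU}}
\def\Sp{\mathrm{Sp}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ric{\mathrm{Ric}}
\def\id{\mathrm{id}}
\def\st{\mathrm{st}}

\theoremstyle{remark}
\newtheorem{pb}{Problem}
\theoremstyle{plain}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{co}[thry]{Corollary}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{dt}[thry]{Definition}
\newtheorem{re}[thry]{Remark}
\newtheorem*{th-cycle}{Theorem \ref{cycle}}
\newtheorem*{th-main}{Theorem \ref{main}}
\newtheorem*{th-infinite}{Corollary \ref{infinite}}

\begin{document}

\title[Douady spaces in instanton moduli spaces]{Douady spaces in instanton moduli spaces over Hopf surfaces and compact strong HKT manifolds}
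\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=(\C^2\setminus\{0\})/\Lambda$ be a Hopf surface defined by a group of homotheties. We prove that every Douady space $X^{[k]}$ is a finite \'etale cover of a component of the fixed locus of a finite group acting on an instanton moduli space over $X$. This component is a compact analytic cycle, so it stays away from the reductions and from the Uhlenbeck boundary.

We deduce a non-K\"ahlerian counterpart of the theorem of Beauville and Fujiki. For $k\geq 2$ the manifold $X^{[k]}$ carries a generalized K\"ahler metric with vanishing Bismut Ricci form, and this metric is strong HKT with Bismut holonomy $\Sp(k-1)$. In every dimension $4k\geq 8$ we obtain infinitely many compact strong HKT manifolds, none of which is locally a product of a Lie group and a hyperk\"ahler manifold.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

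Let $(X,g)$ be a Gauduchon surface, and let ${\cal M}^\st$ be a moduli space of stable bundles on $X$ with fixed determinant. By the Kobayashi-Hitchin correspondence \cite{Bu}, \cite{LT}, ${\cal M}^\st$ is a moduli space of irreducible instantons, and the $L^2$-product endows its smooth part with a pluriclosed metric \cite{LT}. This space has ends of two kinds: the instantons can bubble, or they can become reducible. When $X$ is non-K\"ahlerian, even the complex structure is lost in general at the reductions. In rank 2, Teleman \cite{Te3} computed the homological boundary which an analytic cycle of ${\cal M}^\st$ leaves on the circles of reductions. This was a step in his gauge theoretical approach to the classification of class VII surfaces \cite{Te1}, in which compact subspaces of ${\cal M}^\st$ also play an important role \cite{Te2}. A proof of the global spherical shell conjecture, the goal of that approach, has been announced in \cite{Op}; it will not be used here.

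This article deals with the other classical purpose of moduli spaces of bundles: the construction of compact manifolds with special geometry. In the K\"ahlerian framework the model result is due to Fujiki and Beauville \cite{Be}: the Douady spaces of a K3 surface or of a torus are hyperk\"ahler. By a theorem of Boyer \cite{Bo} there is exactly one more class of compact hypercomplex surfaces, namely the quaternionic Hopf surfaces. They belong to class VII, and their natural connections have torsion.

Recall that a Hermitian manifold $(M,g,J)$ has a unique Hermitian connection whose torsion is a 3-form $H_J$, the Bismut connection \cite{Bi}. The metric is pluriclosed if $dH_J=0$. Pluriclosed metrics whose Bismut connection has vanishing Ricci form are the non-K\"ahlerian Calabi-Yau metrics of \cite{GJS}; they are fixed points of the pluriclosed flow. A pair of Hermitian complex structures with opposite closed torsion forms is a generalized K\"ahler structure \cite{Gu}. A hyper-Hermitian structure is called {\it strong HKT} if all its complex structures have the same closed torsion form \cite{HP}, \cite{GP}. In dimension $4k$ their common Bismut connection has holonomy in $\Sp(k)$, and the structure is hyperk\"ahler when the torsion vanishes.

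\begin{re}\label{known}
Compact strong HKT manifolds have been constructed using Lie groups \cite{SSTV}, \cite{Jo}, \cite{GP}, quaternionic representations \cite{BF}, and mapping tori \cite{BFG}. All the compact examples known to us are locally products of a hyperk\"ahler manifold and a Lie group with a bi-invariant metric. We refer to \cite{BFGV} for the structure theory; it is shown there that the holonomy of a compact example which is not hyperk\"ahler is a proper subgroup of $\Sp(k)$.
\end{re}

\begin{pb}
Construct compact strong HKT manifolds which are not locally of this form. In particular, decide whether the Douady spaces of Hopf surfaces carry such structures.
\end{pb}

Instantons are relevant for this problem because of the results of Hitchin \cite{Hi} and Moraru-Verbitsky \cite{MV}: the instanton moduli spaces over a quaternionic Hopf surface are strong HKT. Witten \cite{Wi} has studied them as targets of sigma models, in connection with the symmetric products of $S^3\times S^1$. But these spaces are not compact. We are led to

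\begin{pb}
Find compact submanifolds of ${\cal M}^\st$ which are analytic with respect to all the complex structures induced from $X$.
\end{pb}

We explain now our answer to Problem 2. Let $\Lambda\subset\C^*$ be a discrete cocompact subgroup, so $\Lambda\simeq\Z\times\Z/m$ for an integer $m\geq 1$. The Hopf surface $X:=(\C^2\setminus\{0\})/\Lambda$ is a principal bundle over $\P^1$, whose group is the elliptic curve $T:=\C^*/\Lambda$. Denote by $X^{[k]}$ the Douady space of length $k$ subspaces of $X$, and by $T[n]$ the $n$-torsion subgroup of $T$.

\begin{th-cycle}
Let $k\geq1$, and let $n\geq k+2$ be prime to $km$. Let ${\cal M}^\st$ be the moduli space of stable rank $n$ bundles on $X$ with trivial determinant and $c_2=nk$. Then $T[n]$ acts freely on $X^{[k]}$, and $X^{[k]}/T[n]$ is biholomorphic to a connected component of the fixed locus of $T[n]$ in ${\cal M}^\st$.
\end{th-cycle}

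The bundles of this component are relative Fourier-Mukai transforms of ideal sheaves. The idea comes from the theory of algebraic elliptic surfaces, where such transforms identify Hilbert schemes with moduli spaces of bundles whose rank and fiber degree are coprime \cite{Br}. On a Hopf surface every bundle has fiber degree 0 (see \cite{BH} for the rank 2 theory), and the role of the coprimality condition will be played by the irreducibility of the theta representation. In gauge theoretical terms we are dealing with twisted instantons in the sense of 't~Hooft \cite{tH} over $X/T[n]$. Their charge is $k/n<1$, which explains why they cannot bubble.

The main result of this article solves Problem 1.

\begin{th-main}
Let $k\geq 2$, and let $I$ be the natural complex structure of $X^{[k]}$. There exist a Riemannian metric $g$ and a hypercomplex structure $(J_u)_{u\in S^2}$ on $X^{[k]}$ such that
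\begin{enumerate}[1.]
\item $(g,(J_u))$ is strong HKT, and $(g,I,J_u)$ is generalized K\"ahler for every $u$,
\item The pluriclosed structure $(g,I)$ has vanishing Bismut Ricci form,
\item The holonomy group of the Bismut connection of $(g,(J_u))$ is $\Sp(k-1)$.
\end{enumerate}
\end{th-main}

The first statement follows from Theorem \ref{cycle} and the theorem of Hitchin. The second uses the theory of steady solitons. For the third we regard the Bismut connection of $(J_u)$ as a holomorphic structure with respect to $I$, following \cite{Bi}, and we read off its holonomy along the exceptional divisor of $X^{[k]}$. This is in the spirit of the algebraic holonomy of Balaji and Koll\'ar \cite{BK}.

Our applications concern the universal cover of $X^{[k]}$. It splits as $\R\times N$, where $N$ is a compact simply connected manifold, the analogue of a generalized Kummer variety. Computing its second homology group we obtain

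\begin{th-infinite}
For every $k\geq2$ there exist infinitely many compact strong HKT manifolds of dimension $4k$ and holonomy $\Sp(k-1)$ whose universal covers have pairwise different homotopy types. None of them is locally a product of a hyperk\"ahler manifold and a Lie group with a bi-invariant metric.
\end{th-infinite}

The manifolds $N$ also give simply connected 7-manifolds with $\mathrm{G}_2$-structures of closed torsion, and simply connected non-K\"ahlerian Calabi-Yau manifolds (Corollary \ref{products}). For non-K\"ahlerian Calabi-Yau metrics in complex dimension 3, which are studied by different methods, we refer to \cite{ABLS}, \cite{ALL}. Note that our strong HKT manifolds have $b_1=1$; we do not obtain simply connected ones.

\section{Hopf surfaces and the geometry of their instanton moduli spaces}

\subsection{Connections with closed torsion}

Let $(M,g)$ be a Riemannian manifold with Levi-Civita connection $\nabla^g$, and let $H$ be a closed 3-form. The formula
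$$g(\nabla^\pm_vw,\cdot)=g(\nabla^g_vw,\cdot)\pm\frac12H(v,w,\cdot)$$
defines metric connections with torsion $\pm H$. Their curvature tensors are related by the identity \cite{Bi}
\begin{equation}\label{pair}
R^+(v,w,v',w')=R^-(v',w',v,w)\ .
\end{equation}
The torsion form $H_J$ of a Hermitian structure $(g,J)$ equals $d^c\omega_J$ up to a universal sign, so it is compatible with restriction to complex submanifolds. We identify $S^2$ with the sphere of unit imaginary quaternions.

\begin{dt}
A $(4,2)$-structure on $M$ consists of a metric $g$, a closed 3-form $H$, a $g$-Hermitian complex structure $I$ with $H_I=-H$, and a $g$-Hermitian hypercomplex structure $(J_u)_{u\in S^2}$ with $H_{J_u}=H$ for all $u$.
\end{dt}

Therefore $\nabla^-I=0$ and $\nabla^+J_u=0$. The first statement of Theorem \ref{main} asserts the existence of a $(4,2)$-structure. We will need the steady soliton equations
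\begin{equation}\label{soliton}
\Ric^g+\nabla^gdf=\frac14H^2\ ,\quad d^*H+\iota_{\nabla f}H=0\ ,
\end{equation}
where $H^2(v,v):=\sum_{a,b}H(v,e_a,e_b)^2$ in an orthonormal frame. They are invariant under $H\mapsto-H$. The following facts are known.

\begin{pr}\label{solitons}
Let $(M,g,J)$ be a compact pluriclosed manifold with Bismut connection $\nabla$, torsion $H$, Bismut Ricci form $\rho$ and Lee form $\theta$.
\begin{enumerate}[1.]
\item If $\rho=0$, then there exists a function $f$ satisfying (\ref{soliton}).
\item If $f$ satisfies (\ref{soliton}), then the vector field $\zeta:=(\theta-df)^\sharp$ is holomorphic and, up to a universal sign, $\rho(v,w)=g(\nabla_v\zeta,Jw)$.
\end{enumerate}
\end{pr}

For the first statement see \cite[Chapter 8]{GS}, \cite{ABLS}. The holomorphy of $\zeta$ is proved in \cite{SU}. The formula for $\rho$ follows from the identity $\pm\rho(v,w)=(\Ric^\nabla+\nabla\theta)(v,Jw)$ of \cite{IP}, because (\ref{soliton}) is equivalent to $\Ric^\nabla+\nabla df=0$.

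\subsection{The Hopf surface and its Douady spaces}\label{HopfSection}

Identify $\C^2$ with $\H$, the scalars acting on the right, and put $W:=\H\setminus\{0\}$. For a tangent vector $v$ at $y\in W$ define
$$g_X(v,v):=\frac{|v|^2}{|y|^2}\ ,\quad Iv:=vi\ ,\quad J_uv:=v\,y^{-1}\bar u\,y\ .$$
The metric $g_X$ is bi-invariant on the group $W$, the structure $I$ is left invariant, and the structures $J_u$ are right invariant. The inversion $y\mapsto y^{-1}$ transforms $J_u$ into right multiplication by $\bar u$, so $(J_u)$ is a hypercomplex structure. It induces the same orientation as $I$, because at any point all these structures are right multiplications by unit imaginary quaternions.

The connection $\nabla^+$ for which the right invariant vector fields are parallel preserves $g_X$ and $J_u$. Its left invariant counterpart $\nabla^-$ preserves $g_X$ and $I$. Their torsions are opposite closed 3-forms $\pm H_X$. We obtain a $(4,2)$-structure on $W$, which is invariant under $\C^*$. Therefore:

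\begin{re}\label{HopfRem}
The surface $X=W/\Lambda$ has a $T$-invariant $(4,2)$-structure, whose connection $\nabla^+$ has trivial holonomy. The group $\SU(2)=\Sp(1)$ acts on $X$ by left multiplication. This action commutes with $T$ and preserves $g_X$, $I$ and $H_X$.
\end{re}

Unless otherwise stated, holomorphic objects on $X$ refer to $I$, and stability refers to $g_X$. Let $\pi:X\to\P^1$ be the projection; the action of $T$ will be written additively. Since $b_2(X)=0$, any line bundle has degree 0 on the fibers of $\pi$, and any irreducible curve of $X$ is a fiber. The canonical bundle ${\cal K}=\pi^*{\cal O}(-2)$ has negative degree, and $\chi({\cal O}_X)=0$. The non-zero Hodge numbers are $h^{0,0}=h^{0,1}=h^{2,1}=h^{2,2}=1$. The holomorphic vector fields of $X$ are the linear ones, so they form the Lie algebra $\mathfrak{gl}(2,\C)$.

The Douady space $X^{[k]}$ is a compact connected complex manifold of dimension $2k$. We recall its description in codimension 1 \cite[section 6]{Be}. Let $U\subset X^k$ be the complement of the diagonals, and let $U_*\supset U$ be the set of $k$-tuples with at least $k-1$ distinct entries. The complement of $U_*$ has codimension at least 4, and $\Delta:=U_*\setminus U$ is smooth of codimension 2. Let $\beta:\tilde U\to U_*$ be the blow up of $\Delta$. There is a holomorphic map
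$$q:\tilde U\to X^{[k]}$$
which identifies $\tilde U/\Sg_k$ with the complement of an analytic set of codimension at least 2. For $k\geq2$ one has $\pi_1(X^{[k]})\simeq H_1(X,\Z)\simeq\Lambda$.

We denote holomorphic tangent bundles by $\Theta$. The theorem of Hartogs and the K\"unneth formula give
\begin{equation}\label{fields}
H^0(U,\Theta)^{\Sg_k}=\mathfrak{gl}(2,\C)\ ,\quad H^0(U,\Omega^1)=0\ .
\end{equation}
In particular any holomorphic vector field on $X^{[k]}$ is induced by one on $X$.

\subsection{The structure of the moduli space}

We use the following theorem of Hitchin \cite{Hi}, which builds on \cite{LT} (see also \cite{MV}, \cite{BCG}).

\begin{thry}\label{Hitchin}
Let $(X,g_X)$ be a compact oriented Riemannian 4-manifold. Let $I$, $J$ be Hermitian complex structures inducing the orientation, with closed torsion forms $-H_X$, $H_X$. Let ${\cal M}$ be the manifold of gauge classes of regular irreducible ASD connections in an $\SU(n)$-bundle over $X$.

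The two complex structures of ${\cal M}$ given by the Kobayashi-Hitchin correspondences for $I$ and $J$ are Hermitian with respect to the same metric, and their torsion forms are opposite and closed. More precisely, $T_{[A]}{\cal M}$ can be identified with each of the two slices
$$\{a\in A^1(\mathrm{ad})\,|\ d_A^+a=0,\ d_A^*a=\pm*(H_X\wedge a)\}\ .$$
On both slices the metric is the $L^2$-product. The first complex structure is given by $a\mapsto-a\circ I$ on one slice, and the second by $a\mapsto-a\circ J$ on the other.
\end{thry}

Let $X$ be our Hopf surface, and let ${\cal M}^\st$ be the moduli space of stable rank $n$ bundles with trivial determinant and fixed $c_2$. Since ${\cal K}$ has negative degree, a stable bundle $E$ admits no non-trivial morphism to $E\otimes{\cal K}$. By Serre duality $H^2(\End_0(E))=0$, so all the points of ${\cal M}^\st$ are regular. We apply Theorem \ref{Hitchin} to the pairs $(I,J_u)$. The metric and the torsion form of ${\cal M}^\st$ are determined by $(g_X,I)$, so they do not depend on $u$. The complex structures induced by the $J_u$ act pointwise on a common slice, so they satisfy the quaternionic relations. All these constructions are natural with respect to symmetries. We obtain, as in \cite{MV}:

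\begin{co}\label{ModuliStr}
The complex manifold ${\cal M}^\st$ has a $T$-invariant $(4,2)$-structure whose component $I$ is its natural complex structure. The group $\SU(2)$ acts on ${\cal M}^\st$ by holomorphic isometries.
\end{co}

\section{The Douady space as a component of a fixed locus}

In this section $k\geq 1$, and $n\geq k+2$ is prime to $km$. We put $\Gamma:=T[n]$.

\subsection{The bundles $E_Z$}

Let ${\cal N}$ be a line bundle of degree $n$ on $T$, and put $V:=H^0(T,{\cal N})$. We use the same symbol for the pull back of ${\cal N}$ to $X\times T$. Consider the maps
$$p,\,a:X\times T\to X\ ,\quad p(x,t):=x\ ,\quad a(x,t):=x+t\ .$$
They identify $X\times T$ with $X\times_{\P^1}X$. For $Z\in X^{[k]}$ define
$$E_Z:=p_*(a^*{\cal I}_Z\otimes{\cal N})\subset p_*{\cal N}=V\otimes{\cal O}_X\ .$$
A local section of $E_Z$ is a holomorphic map $x\mapsto v(x)\in V$ such that the section $v(x)(t)$ of ${\cal N}$ vanishes on the subspace $\{x+t\in Z\}$.

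\begin{lm}\label{bundles}
The sheaves $E_Z$ form a holomorphic family of rank $n$ bundles parameterized by $X^{[k]}$. Moreover
\begin{enumerate}[1.]
\item $\det(E_Z)=\pi^*{\cal O}(-k)$ and $c_2(E_Z)=nk$,
\item The subsheaf $E_Z\subset V\otimes{\cal O}_X$ determines $Z$,
\item The restriction map $V^\vee\to\Hom(E_Z,{\cal O}_X)$ is an isomorphism.
\end{enumerate}
\end{lm}
\begin{proof}
The sheaf ${\cal I}_Z$ is torsion free, hence flat over $\P^1$. By the fiberwise flatness criterion, the universal ideal sheaf is flat over $X^{[k]}\times\P^1$. Therefore its pull back via $a$ is flat over $X^{[k]}\times X$ via $p$.

The restriction of ${\cal I}_Z$ to a fiber $F$ of $\pi$ is an extension of ${\cal O}_F(-Z\cap F)$ by a torsion sheaf. After tensoring with a line bundle of degree $n$, this quotient has degree at least $n-k\geq2$. It follows that the restriction of $a^*{\cal I}_Z\otimes{\cal N}$ to any fiber of $p$ has $h^0=n$, $h^1=0$, and is globally generated. By Grauert's theorem the $E_Z$ form a family of rank $n$ bundles, the first direct image vanishes, and the evaluation map $p^*E_Z\to a^*{\cal I}_Z\otimes{\cal N}$ is surjective. The last property proves 2.

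We have an exact sequence
$$0\to E_Z\to V\otimes{\cal O}_X\to S_Z\to0\ ,\quad S_Z:=p_*(a^*{\cal O}_Z\otimes{\cal N})\ .$$
The functor $p_*(a^*(\cdot)\otimes{\cal N})$ is exact on sheaves with finite support. It maps the structure sheaf of a point to a line bundle of degree $n$ on the fiber through this point. Hence $S_Z$ is a successive extension of $k$ such line bundles. This gives $\det(E_Z)$, and shows that $\chi(E_Z)=-nk$. By the Riemann-Roch theorem $c_2(E_Z)=nk$.

If $L$ is a line bundle of degree $n$ on a fiber, then ${\cal E}xt^1(L,{\cal O}_X)$ is a line bundle of degree $-n$ on this fiber, so $\mathrm{Ext}^1(L,{\cal O}_X)=0$. Therefore $\mathrm{Ext}^1(S_Z,{\cal O}_X)=0$. Since $\Hom(S_Z,{\cal O}_X)=0$, this proves 3.
\end{proof}

\subsection{The theta group and stability}

For $\tau\in\Gamma$ the translate of ${\cal N}$ by $\tau$ is isomorphic to ${\cal N}$. An isomorphism defines an automorphism of $V$ which translates the zero divisors by $\tau$. These automorphisms form the theta group ${\cal G}\subset\GL(V)$, a central extension of $\Gamma$ by $\C^*$. It acts irreducibly on $V$, and its commutator pairing $\Gamma\times\Gamma\to\C^*$ is non-degenerate \cite{Mu}.

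Let $\gamma\in{\cal G}$ lie over $\tau$. The description of the sections of $E_Z$ gives the following equalities between subsheaves of $V\otimes{\cal O}_X$:
\begin{equation}\label{equiv}
\gamma E_Z=E_{Z+\tau}\ ,\quad \tau^*E_Z=E_{Z-\tau}\ .
\end{equation}
Therefore the operators $\gamma\circ\tau^*$ define an action of ${\cal G}$ on $E_Z$, which lifts the action of $\Gamma$ on $X$.

\begin{lm}\label{stable}
The bundle $E_Z$ is stable.
\end{lm}
\begin{proof}
Let ${\cal F}\subset E_Z$ be a subsheaf of rank $r>0$. There is a non-trivial morphism $\det({\cal F})\to\wedge^rV\otimes{\cal O}_X$, and all the curves of $X$ are fibers. Hence $\det({\cal F})=\pi^*{\cal O}(d)$ for an integer $d\leq0$, and the slope of ${\cal F}$ is $d/r$ up to a fixed positive factor. These slopes form a discrete set which is bounded from above. By the usual argument there is a largest subsheaf ${\cal F}$ of maximal slope. It is saturated and, being unique, it is ${\cal G}$-invariant.

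For a general fiber $F$ the restriction ${\cal F}|_F$ is a subbundle of degree 0 of $V\otimes{\cal O}_F$. The associated map from $F$ to a Grassmannian is constant, so ${\cal F}|_F=V'\otimes{\cal O}_F$ for a subspace $V'\neq0$ of $V$. This subspace is ${\cal G}$-invariant, hence $V'=V$ and ${\cal F}=E_Z$. Thus $E_Z$ is semistable. Its slope $-k/n$ cannot be written as $d/r$ with $0<r<n$, because $k$ is prime to $n$.
\end{proof}

\subsection{The compact cycle}

The line bundle $\pi^*{\cal O}(k)$ is defined by a character of $\Lambda$. Since $n$ is prime to $m$, this character has an $n$-th root. Let ${\cal R}$ be the line bundle defined by such a root; its isomorphism class is invariant under $T\times\SU(2)$. By Lemmas \ref{bundles}, \ref{stable} we obtain a holomorphic map
$$\Phi:X^{[k]}\to{\cal M}^\st\ ,\quad\Phi(Z):=[E_Z\otimes{\cal R}]\ .$$
It is $\SU(2)$-equivariant, because $\SU(2)$ commutes with $T$.

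\begin{thry}\label{cycle}
Let $k\geq1$, and let $n\geq k+2$ be prime to $km$. Let ${\cal M}^\st$ be the moduli space of stable rank $n$ bundles on $X$ with trivial determinant and $c_2=nk$. Then $T[n]$ acts freely on $X^{[k]}$, and $X^{[k]}/T[n]$ is biholomorphic to a connected component of the fixed locus of $T[n]$ in ${\cal M}^\st$.
\end{thry}
\begin{proof}
The group $\Gamma$ acts freely on $X$. If $\tau\in\Gamma$ fixes $Z$, its order divides both $k$ and $n$, so $\tau=0$. By (\ref{equiv}) the map $\Phi$ is $\Gamma$-invariant, and takes values in the fixed locus $({\cal M}^\st)^\Gamma$, which is a complex submanifold.

We claim that the fibers of $\Phi$ are the $\Gamma$-orbits. Suppose that $E_Z\simeq E_{Z'}$. By Lemma \ref{bundles}.3 the isomorphism is induced by an element $A\in\GL(V)$ with $AE_Z=E_{Z'}$. The operators $\gamma\circ\tau^*$ preserve both $E_Z$ and $E_{Z'}$, and $\tau^*$ commutes with $A$. Hence $A\gamma A^{-1}\gamma^{-1}$ preserves $E_{Z'}$ for every $\gamma\in{\cal G}$. Since $E_{Z'}$ is stable, this commutator is a scalar, and these scalars define a character of $\Gamma$. The commutator pairing is non-degenerate, so there exists $\gamma_0\in{\cal G}$ such that $\gamma_0^{-1}A$ commutes with ${\cal G}$. By Schur's lemma $A\in{\cal G}$. Now (\ref{equiv}) gives $E_{Z'}=E_{Z+\tau}$ for some $\tau\in\Gamma$, and Lemma \ref{bundles}.2 shows that $Z'=Z+\tau$.

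Next we compute the dimension of the fixed locus at $\Phi(Z)$. The center of ${\cal G}$ acts trivially on $\End_0(E_Z)$, so this bundle descends to a bundle ${\cal A}$ on the surface $X/\Gamma$. The tangent space of the fixed locus is
$$H^1(X,\End_0(E_Z))^\Gamma=H^1(X/\Gamma,{\cal A})\ .$$
The groups $H^0$, $H^2$ of $\End_0(E_Z)$ vanish, and so do those of ${\cal A}$. The cover $X\to X/\Gamma$ is \'etale of degree $n^2$, so the Riemann-Roch theorem gives
$$h^1({\cal A})=-\frac1{n^2}\chi(\End_0(E_Z))=\frac{2n\,c_2(E_Z)}{n^2}=2k\ .$$

Thus $\Phi$ induces an injective holomorphic map from the compact connected manifold $X^{[k]}/\Gamma$ to a complex manifold of the same dimension. Such a map is a biholomorphism onto a connected component.
\end{proof}

\section{The metric of the Douady space and its holonomy}

From now on $k\geq2$ and $M:=X^{[k]}$.

\begin{thry}\label{main}
Let $k\geq 2$, and let $I$ be the natural complex structure of $X^{[k]}$. There exist a Riemannian metric $g$ and a hypercomplex structure $(J_u)_{u\in S^2}$ on $X^{[k]}$ such that
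\begin{enumerate}[1.]
\item $(g,(J_u))$ is strong HKT, and $(g,I,J_u)$ is generalized K\"ahler for every $u$,
\item The pluriclosed structure $(g,I)$ has vanishing Bismut Ricci form,
\item The holonomy group of the Bismut connection of $(g,(J_u))$ is $\Sp(k-1)$.
\end{enumerate}
\end{thry}

The proof occupies this section. Choose $n$ as in Theorem \ref{cycle}. By Corollary \ref{ModuliStr} the group $\Gamma$ preserves all the complex structures $I$, $J_u$ of ${\cal M}^\st$. Its fixed locus is therefore a complex submanifold with respect to each of them, and inherits a $(4,2)$-structure. Pulling back via the \'etale map $\Phi$, we obtain a $(4,2)$-structure $(g,H,I,(J_u))$ on $M$. This proves the first statement. Note that the natural action of $\SU(2)$ on $M$ preserves $g$ and $I$, hence also $H$.

\subsection{The Ricci form}\label{RicciSection}

The connection $\nabla^+$ has holonomy in $\Sp(k)$, so the Bismut Ricci form of $(g,J_u)$ vanishes. By Proposition \ref{solitons}.1 there exists a function $f$ satisfying (\ref{soliton}). Two such functions differ by a function with vanishing Hessian, hence by a constant. In particular $df$ is $\SU(2)$-invariant.

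\begin{lm}\label{parallel}
There exists an $\SU(2)$-invariant unit vector field $\xi$ on $M$ such that $\nabla^g\xi=0$ and $\iota_\xi H=0$. It is holomorphic with respect to $I$, and parallel with respect to $\nabla^+$ and $\nabla^-$.
\end{lm}
\begin{proof}
Since $b_1(M)=1$, there is a closed 1-form $\alpha\neq0$ with $d^*(e^{-f}\alpha)=0$. Put $\xi:=\alpha^\sharp$. The weighted Bochner formula and (\ref{soliton}) give
$$\int_M\Big(|\nabla^g\xi|^2+\frac14H^2(\xi,\xi)\Big)e^{-f}\mathrm{vol}_g=0\ .$$
Hence $\nabla^g\xi=0$ and $\iota_\xi H=0$, and we can normalize $\xi$. It follows that $\nabla^\pm\xi=0$, and that $L_\xi=\nabla^g_\xi=\nabla^-_\xi$ on tensors. In particular $L_\xi I=0$. The space of $\nabla^g$-parallel vector fields has dimension at most $b_1(M)=1$, so the connected group $\SU(2)$ fixes $\xi$.
\end{proof}

By (\ref{fields}), the $\SU(2)$-invariant holomorphic vector fields of $M$ correspond to the scalar matrices. They form a real plane, which must be spanned by $\xi$ and $I\xi$. Therefore all of them are $\nabla^-$-parallel.

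Now apply Proposition \ref{solitons}.2 to $(g,I)$, with the same function $f$. The field $\zeta=(\theta_I-df)^\sharp$ is holomorphic and $\SU(2)$-invariant, so $\nabla^-\zeta=0$. Hence the Bismut Ricci form of $(g,I)$ vanishes. This proves the second statement.

\subsection{The holomorphic bundle defined by $\nabla^+$}

In what follows, types refer to $I$. By (\ref{pair}) the curvature of $\nabla^+$ has type $(1,1)$. Thus $\nabla^+$ defines a holomorphic structure ${\cal Q}$ on $T_M\otimes\C$, which has the following description (see \cite{Bi}, \cite{GJS}).

One has $\nabla^+_vw=\nabla^-_wv+[v,w]$, and $\nabla^-$ preserves types. Therefore $T^{0,1}_M$ is a holomorphic subbundle of ${\cal Q}$, and the quotient is the holomorphic tangent bundle. The metric identifies this subbundle with $\Omega^1$, so we obtain an extension
\begin{equation}\label{ext}
0\to\Omega^1\to{\cal Q}\to\Theta\to0\ .
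\end{equation}
If $v$ has type $(0,1)$ and $w$, $w'$ have type $(1,0)$, then $g(\nabla^+_vw,w')=H(v,w,w')$. This shows that (\ref{ext}) is defined by the $\bar\partial$-closed form $H^{2,1}$. In particular a local solution $b\in A^{2,0}$ of the equation $\bar\partial b=H^{2,1}$ defines a local holomorphic splitting.

The same construction applies to $X$, and to $X^k$ endowed with the product structure. By Remark \ref{HopfRem} the bundle ${\cal Q}_X$ is trivial. Since $\Theta_X$ is not trivial, it cannot be a direct summand of ${\cal Q}_X$, so the class of $H_X^{2,1}$ generates $H^1(X,\Omega^2)\simeq\C$. Denote by $H_0$ the torsion form of $X^k$. The corresponding bundle is
$${\cal Q}_0=Q\otimes{\cal O}_{X^k}\ ,\quad Q:=(\C^4)^{\oplus k}\ ,$$
where $\Sg_k$ acts on $Q$ by permuting the summands.

The map $q$ is \'etale on $U$. Hence $q^*{\cal Q}$ and ${\cal Q}_0$ restrict to extensions of $\Theta_U$ by $\Omega^1_U$, which we now compare.

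\begin{lm}\label{comparison}
There exist $c\in\C^*$ and an $\Sg_k$-equivariant holomorphic isomorphism $\psi:q^*{\cal Q}|_U\to{\cal Q}_0|_U$ with the following property.

Let $x\in\Delta$, and let $s$ be the transposition which fixes $x$. Choose a holomorphic splitting of ${\cal Q}_0$ near $x$, defined by an $s$-invariant $(2,0)$-form. Then for any $\tilde x\in\beta^{-1}(x)$ there exists a holomorphic splitting of ${\cal Q}$ near $q(\tilde x)$ such that, with respect to these splittings, $\psi=\id_\Theta\oplus c^{-1}\id_{\Omega^1}$.
\end{lm}
\begin{proof}
Since $\beta$ blows up a smooth center of codimension 2, one has $\beta_*\Omega^2=\Omega^2$ and $R^1\beta_*\Omega^2=\Omega^1_\Delta$. The Leray spectral sequence gives an exact sequence
$$0\to H^1(U_*,\Omega^2)\to H^1(\tilde U,\Omega^2)\to H^0(\Delta,\Omega^1)\ .$$
Any component of $\Delta$ is the complement of the diagonals in $X^{k-1}$, so the last group vanishes. The complement of $U_*$ has codimension at least 4, so by Scheja's extension theorem \cite{Sc} the first group is $H^1(X^k,\Omega^2)$. By the K\"unneth formula this is the direct sum of $k$ copies of $H^1(X,\Omega^2)$. Therefore $H^1(\tilde U,\Omega^2)^{\Sg_k}$ is the line generated by $\beta^*H_0^{2,1}$, and
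$$q^*H^{2,1}=c\,\beta^*H_0^{2,1}+\bar\partial b$$
for a constant $c$ and a smooth $(2,0)$-form $b$ on $\tilde U$. Averaging, we can assume that $b$ is $\Sg_k$-invariant.

Suppose that $c=0$. Then $b$ splits $q^*{\cal Q}|_U$ equivariantly. By (\ref{fields}) the space of invariant holomorphic sections of this bundle is $\mathfrak{gl}(2,\C)$. It contains the 4-dimensional space spanned by the $\nabla^+$-parallel fields $\xi$, $J_u\xi$, so all its elements are parallel. But the field $z_1\partial/\partial z_1$ vanishes at any $k$-tuple of distinct points of the fiber $z_1=0$. This contradiction shows that $c\neq0$. The form $b$, followed by multiplication by $c^{-1}$ on $\Omega^1$, defines $\psi$.

Let $b_0$ be the $s$-invariant primitive of $H_0^{2,1}$ which defines the chosen splitting, and let $b_1$ be a primitive of $H^{2,1}$ near $q(\tilde x)$. The form $q^*b_1-c\,\beta^*b_0-b$ is holomorphic and $s$-invariant near $\tilde x$. Since $s$ acts at $\tilde x$ as a reflection, this form is the pull back of a holomorphic form defined near $q(\tilde x)$. Subtracting the latter from $b_1$, we obtain the desired splitting.
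\end{proof}

\subsection{The holonomy group}

The fields $\xi$, $J_u\xi$ span a quaternionic line of $\nabla^+$-parallel vectors. Therefore the holonomy group of $\nabla^+$ is contained in $\Sp(k-1)$. Let $G$ be the complexification of its closure, and let $\g$ be the Lie algebra of $G$. The group $G$ is reductive, and the connection defines a holomorphic reduction of the structure group of ${\cal Q}$ to $G$.

Via $\psi$ this reduction becomes a holomorphic map from $U$ to the affine variety $\GL(Q)/G$. This map extends to the compact manifold $X^k$, so it is constant. We can therefore regard $G$ as a subgroup of $\GL(Q)$, in such a way that the reduction is given over $U$ by $U\times G$. It is $\Sg_k$-invariant, because it is pulled back from $M$. Hence
$$\Sg_k\subset G\subset\Sp(2k-2,\C)\ .$$
Here $\Sp(2k-2,\C)$ is the symplectic group of a vector space $P$ of dimension $2k-2$, and $Q\simeq\C^4\oplus P\oplus P$, the action on $\C^4$ being trivial.

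Let $R$ be the reflection representation of $\Sg_k$. Since $Q\simeq\C^4\oplus R^{\oplus4}$ as a representation of $\Sg_k$, we have $P\simeq\C^2\otimes R$. By Schur's lemma the symplectic form $\varpi$ of $P$ is the tensor product of a symplectic form on $\C^2$ and the invariant scalar product of $R$. For a transposition $s$, denote by $P_s\subset P$ its $(-1)$-eigenspace. It is a symplectic plane, so $\mathfrak{sl}(P_s)$ is a subalgebra of $\mathfrak{sp}(P)$.

\begin{lm}\label{root}
For any transposition $s$ one has $\mathfrak{sl}(P_s)\subset\g$.
\end{lm}
\begin{proof}
We may assume that $s=(12)$. Let $Q^\pm\subset Q$ be the eigenspaces of $s$. Fix a point $x\in\Delta$ with $x_1=x_2$, and a splitting of ${\cal Q}_0$ near $x$ as in Lemma \ref{comparison}. This identifies $Q$ with $\Theta_x\oplus\Omega^1_x$, compatibly with $s$.

Use linear coordinates on $X$ near $x_1$, and let $e$ be a line in $\C^2$. Write $x_1-x_2=(y_1,y_2)$, where the axes are chosen so that $e=\{y_2=0\}$. Let $\tilde x\in\beta^{-1}(x)$ be the point defined by $e$. Near $q(\tilde x)$ the functions $y_1^2$, $y_2/y_1$, the sum $x_1+x_2$ and the points $x_3,\dots,x_k$ are coordinates on $M$.

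Consider the curve through $\tilde x$ given by $(y_1,y_2)=(z,0)$, the other variables being constant. Put $L_0:=Q[[z]]$. Via $\psi$, the formal sections of $q^*{\cal Q}$ along this curve form a lattice $L\subset Q((z))$. By Lemma \ref{comparison}, $L$ is generated by
$$z^{-1}\frac{\partial}{\partial y_1}\ ,\quad z^{-1}dy_2\ ,\quad z\frac{\partial}{\partial y_2}\ ,\quad z\,dy_1\ ,$$
and by the coordinate vector fields and differentials of the other variables. The same elements, without the powers of $z$, generate $L_0$.

Let $F^i$ be the image of $L_0\cap z^iL$ in $Q=L_0/zL_0$. We obtain a filtration of $Q$, which is preserved by $s$:
$$F^2=0\ ,\quad F^1=\Big\langle\frac{\partial}{\partial y_1},dy_2\Big\rangle\subset Q^-\ ,\quad F^0=F^1\oplus Q^+\ ,\quad F^{-1}=Q\ .$$

The reduction of ${\cal Q}$ to $G$ is defined on the whole of $M$. A local section of it near $q(\tilde x)$ gives an element $\gamma\in G(\C((z)))$ with $L=\gamma L_0$. Multiplying on the right by a constant, we can assume that $\gamma$ takes values in the identity component $G^0$. By the Cartan decomposition, $\gamma=\kappa z^\mu\kappa'$, where $\kappa$, $\kappa'\in G^0(\C[[z]])$ and $\mu$ is a cocharacter of $G^0$. It follows that $F^i$ is the image under $\kappa(0)$ of the sum of the weight spaces of $\mu$ of weight at most $-i$.

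Hence there exists $h\in\g$ which preserves the filtration and acts on $F^i/F^{i+1}$ as multiplication by $i$. The element $h_e:=\frac12(h+shs^{-1})$ of $\g$ has the same properties, and commutes with $s$. Therefore $h_e$ vanishes on $Q^+$, and its $(+1)$-eigenspace is $F^1$. In particular $h_e\in\g\cap\mathfrak{sl}(P_s)$.

The plane $F^1$ determines the line $e$, and $e$ is arbitrary. So the elements $h_e$ do not all lie on one line, and $\g\cap\mathfrak{sl}(P_s)$ has dimension at least 2. On the other hand this Lie algebra is an ideal in the centralizer of $s$ in $\g$, so it is reductive. The only reductive subalgebra of $\mathfrak{sl}(P_s)$ of dimension at least 2 is $\mathfrak{sl}(P_s)$ itself.
\end{proof}

We can now complete the proof of Theorem \ref{main}. Identify $\mathfrak{sp}(P)$ with the symmetric square $S^2P$, so that $\mathfrak{sl}(P_s)=S^2P_s$. Let $P_i$ be the plane associated with the transposition $(i,i+1)$, and put $P_{\leq i}:=P_1+\dots+P_i$. We prove by induction that $S^2P_{\leq i}\subset\g$. For $i=1$ this is Lemma \ref{root}.

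Suppose that the claim holds for some $i<k-1$, and let $v\in P_{\leq i}$, $w\in P_{i+1}$. Then $v^2$, $w^2\in\g$, and $[v^2,w^2]$ is a non-zero multiple of $\varpi(v,w)\,vw$. The planes $P_i$, $P_{i+1}$ are not $\varpi$-orthogonal, so the pairs with $\varpi(v,w)\neq0$ are dense. Therefore $vw\in\g$ for all $v$, $w$, which proves the claim for $i+1$. Since $P_{\leq k-1}=P$, we obtain $\g=\mathfrak{sp}(P)$.

Thus the holonomy group is dense in $\Sp(k-1)$. Its Lie algebra is then an ideal of the simple algebra $\mathfrak{sp}(k-1)$. This ideal cannot vanish, because the holonomy group would then be a quotient of the abelian group $\pi_1(M)$. Hence the holonomy group is $\Sp(k-1)$. \qed

\section{Applications}

The following result describes the universal cover of $M=X^{[k]}$, endowed with the metric of Theorem \ref{main}. Recall that $\Lambda\simeq\Z\times\Z/m$.

\begin{pr}\label{topology}
The universal cover $\tilde M$ is isometric to $\R\times N$, where $N$ is a compact simply connected manifold of dimension $4k-1$. Moreover
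\begin{enumerate}[1.]
\item If $k\geq3$, then $b_2(N)=1$. If $k=2$, then $b_2(N)=2$ for odd $m$, and $b_2(N)=4$ for even $m$,
\item If $m$ is odd, the torsion subgroup of $H_2(N,\Z)$ has a quotient isomorphic to $\Z/m$,
\item $N$ is not homotopy equivalent to a product of a Lie group and a compact hyperk\"ahler manifold.
\end{enumerate}
\end{pr}
\begin{proof}
The parallel field $\xi$ gives the splitting. Since $b_1(M)=1$, the dual 1-form defines a fibration of $M$ over a circle with connected fibers. The fundamental group of a fiber is $\Z/m$, and $N$ is its universal cover. Hence $N$ is compact.
\vspace{1mm}

1. Let $\Lambda_0$ be the kernel of the product map $\Lambda^k\to\Lambda$, and put $Y:=W^k/\Lambda_0$. A transposition fixes pointwise the preimage in $Y$ of the corresponding diagonal. The map $Y/\Sg_k\to X^k/\Sg_k$ is therefore a connected unramified cover with group $\Lambda$, and $\tilde M$ is its pull back to $M$. Up to analytic sets of codimension 2, which do not affect $H^2$, $\tilde M$ is the $\Sg_k$-quotient of the blow up of $Y$ along the preimage of $\Delta$. It follows that $H^2(\tilde M,\Q)$ is the direct sum of $H^2(Y,\Q)^{\Sg_k}$ and the space with basis the irreducible exceptional divisors $D_1,\dots,D_r$ of $\tilde M$.

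Since $W^k$ is 2-connected, $H^2(Y,\Q)=H^2(\Lambda_0,\Q)$. This is the second exterior power of the reflection representation, so it has no non-zero invariants. The preimage in $Y$ of the diagonal $x_1=x_2$ consists of the classes of the points $(w,w\lambda,w_3,\dots,w_k)$, where $\lambda\in\Lambda$. It is connected if $k\geq3$. If $k=2$, its components correspond to the classes of $\lambda$ modulo squares. This gives the stated values of $r=b_2(N)$.
\vspace{1mm}

2. Since $\pi_2(X)=0$, one has $H_2(X,\Z)=H_2(\Lambda,\Z)\simeq\Z/m$, and this group is generated by a fiber of $\pi$. Choose a class in $H^2(X,\Z/m)$ with value 1 on the fibers. Represent it by a map from $X$ to a topological abelian group of type $K(\Z/m,2)$. Summing over the points of a subspace, with multiplicities, we obtain a class $\nu\in H^2(M,\Z/m)$ which is pulled back from $X^k/\Sg_k$.

Write $T\simeq S^1\times S^1$, and choose $x_1,\dots,x_k$ in distinct fibers. Consider the two maps $S^1\times S^1\to M$ given by
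$$(t,t')\mapsto\{x_1+t+t',x_2,\dots,x_k\}\ ,\quad(t,t')\mapsto\{x_1+t,x_2+t',x_3,\dots,x_k\}\ .$$
The class $\nu$ takes the value 1 on the first torus, and the value 0 on the second. The two maps induce the same morphism to $\pi_1(M)=\Lambda$. By Hopf's exact sequence the difference of their homology classes is spherical. It therefore lifts to a class $\sigma\in H_2(\tilde M,\Z)$ with $\langle\nu,\sigma\rangle=1$.

Let $\ell_i\simeq\P^1$ be a general fiber of the contraction of $D_i$. Then $\ell_i\cdot D_j=-2\delta_{ij}$, and $\langle\nu,\ell_i\rangle=0$. The class
$$2\sigma+\sum_{i=1}^r(\sigma\cdot D_i)[\ell_i]$$
is orthogonal to all the $D_j$, so it is a torsion class by the proof of 1. The value of $\nu$ on it is 2, which generates $\Z/m$ when $m$ is odd.
\vspace{1mm}

3. In such a product both factors would be simply connected. The Lie group would have $b_2=0$, so the hyperk\"ahler factor $K$ would have $b_2(K)=b_2(N)>0$. But a compact hyperk\"ahler manifold of positive dimension has $b_2\geq3$. The only remaining case is $k=2$, $b_2(K)=4$. In this case $\dim K\leq7$, so $K$ would be a K3 surface, which has $b_2=22$.
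\end{proof}

\begin{co}\label{infinite}
For every $k\geq2$ there exist infinitely many compact strong HKT manifolds of dimension $4k$ and holonomy $\Sp(k-1)$ whose universal covers have pairwise different homotopy types. None of them is locally a product of a hyperk\"ahler manifold and a Lie group with a bi-invariant metric.
\end{co}
\begin{proof}
Apply Theorem \ref{main} with odd $m$. By Proposition \ref{topology}.2 the order of the torsion subgroup of $H_2(N,\Z)$ is unbounded as $m$ varies. Suppose that one of these manifolds is locally a product as in the statement. By the theorems of de Rham and Cheeger-Gromoll, its universal cover would be a product of a Euclidean space, a compact Lie group and a compact hyperk\"ahler manifold. This contradicts Proposition \ref{topology}.3.
\end{proof}

Since $\iota_\xi H=0$ and $dH=0$, the form $H$ is pulled back from $N$. Therefore $\nabla^\pm$ induce connections with closed torsion on $N$, and the holonomy group of $\nabla^+$ on $N$ is $\Sp(k-1)$, acting on $\R^3\oplus\H^{k-1}$. This gives simply connected examples for two related geometries.

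\begin{co}\label{products}
With the notations above:
\begin{enumerate}[1.]
\item There are infinitely many homotopy types of compact simply connected 7-manifolds admitting a $\mathrm{G}_2$-structure which is parallel with respect to a non-flat metric connection whose torsion is a non-zero closed 3-form.
\item Let $N$ be as in Proposition \ref{topology}, and let $N'$ be either another such manifold, or $S^3$. Then the compact simply connected manifold $N\times N'$ has a non-K\"ahlerian complex structure, and a pluriclosed metric with vanishing Bismut Ricci form.
\end{enumerate}
\end{co}
\begin{proof}
1. Take $k=2$. The group $\Sp(1)$, acting on $\R^3\oplus\H$, is a subgroup of $\mathrm{G}_2$. The form $H$ does not vanish identically, because $b_1(M)=1$ and so $(g,I)$ is not K\"ahler.
\vspace{1mm}

2. The unit field $\eta:=I\xi$ is tangent to $N$ and $\nabla^-$-parallel, and $I$ acts on its orthogonal complement $\eta^\perp\subset T_N$. Let $\eta'$ be the analogous field on $N'$; when $N'=S^3$ we use the splitting $W=\R\times S^3$. Define an almost complex structure on $N\times N'$ which agrees with the given ones on $\eta^\perp$ and $\eta'^\perp$, and maps $\eta$ to $\eta'$. It is parallel with respect to the product of the connections $\nabla^-$, whose torsion is closed.

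An almost complex structure which is parallel for a metric connection with skew-symmetric torsion is integrable if and only if the torsion has no $(3,0)$-component. On $\R\times N$ this condition says that $\iota_\eta H$ has type $(1,1)$ on $\eta^\perp$, and that $H|_{\eta^\perp}$ has no $(3,0)$-component. The same holds for $N'$, and together these properties give the condition on $N\times N'$. Thus we obtain a pluriclosed structure. Its Bismut Ricci form is the sum of the forms defined by the two factors, which vanish.

Finally, $N$ and $N'$ are simply connected and odd dimensional, so the top power of any class in $H^2(N\times N',\R)$ vanishes. Hence $N\times N'$ admits no K\"ahler metric.
\end{proof}

\end{document}
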